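\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{fullpage}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Bl}{\mathrm{Bl}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\adj}{\mathrm{adj}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\wt}{\mathrm{wt}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\newtheorem{thm}{Theorem}[section]
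\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Zero-cycles on rationally connected varieties with good reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\renewcommand{\thefootnote}{}
\footnotetext{\emph{2020 Mathematics Subject Classification} 14C25, 14F22, 14G12, 14G20, 14M22.}
\footnotetext{\emph{Keywords}: zero-cycles, good reduction, rationally connected varieties, Brauer--Manin obstruction}}

\begin{abstract}
For every prime $p$, we construct a rationally connected variety over a $p$-adic field that has good reduction and carries a nontrivial zero-cycle class of degree zero. Thus the hypothesis in the vanishing theorem of Koll\'ar and Szab\'o cannot be moved from the special fiber to the generic fiber. The same varieties show that Swinnerton-Dyer's question about primes of good reduction in the Brauer--Manin obstruction has a negative answer in the rationally connected case. They are an explicit Artin--Mumford threefold for $p=2$, and fibrations in Fano hypersurfaces that degenerate along an ordinary elliptic curve for odd $p$.
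\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\label{sect:intro}

A smooth projective variety over a $p$-adic field has \emph{good reduction} if it is the generic fiber of a smooth projective scheme over the ring of integers. It is \emph{rationally connected} if, over an algebraic closure, two general points lie on a rational curve. On a variety with both properties, must any two rational points be rationally equivalent?

Let $X$ be such a variety, and let $A_0(X)\subset\CH_0(X)$ be the group of zero-cycle classes of degree zero. The following is known:
\begin{itemize}
\item $A_0(X)=0$ if $X$ is a surface, by Colliot-Th\'el\`ene \cite{CT83}.
\item $A_0(X)=0$ if the special fiber is \emph{separably} rationally connected, by Koll\'ar and Szab\'o \cite[Theorem~5]{KS03}. If the residue field is moreover large enough, then all rational points are R-equivalent, that is, joined by chains of projective lines over the ground field \cite[Theorem~8]{KS03}.
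\item $A_0(X)$ has no torsion of order prime to $p$, as a consequence of the work of Saito and Sato \cite{SS10}.
\end{itemize}
Among their open problems, Koll\'ar and Szab\'o discuss how far the hypothesis on the special fiber can be weakened. They observe that separability cannot simply be omitted, but the examples they point to have a generic fiber of general type. Our main result is that vanishing can fail with a rationally connected generic fiber, and that this happens at every prime.

\begin{thm}
\label{thm:zeroCycles}
For every prime $p$, there exist a finite extension $L_0/\bQ_p$ and a smooth projective rationally connected variety $X$ over $L_0$, of dimension $p+1$ and with good reduction, such that for every finite extension $L/L_0$:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $A_0(X_L)$ surjects onto $\bZ/p\bZ$, and
\item $X(L)$ contains $p$ points with the same reduction, no two of which are rationally equivalent or R-equivalent.
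\end{enumerate}
For $p=2$, one can take $L_0=\bQ_2$.
\end{thm}

We detect these zero-cycles with Brauer classes, and this leads to a global question. Let $X$ be a smooth projective variety over a number field $K$ whose geometric Picard group is finitely generated and torsion-free. Let $S$ be a finite set of places, containing the archimedean ones, such that $X$ extends to a smooth projective scheme over the $S$-integers. Swinnerton-Dyer asked whether the Brauer--Manin set has the form
\begin{equation}
\label{eqn:SD}
X(\mathbf{A}_K)^{\Br}=Z\times\prod_{v\notin S}X(K_v)
\end{equation}
for an open and closed subset $Z\subset\prod_{v\in S}X(K_v)$ \cite[Question~1]{CTS13}. Colliot-Th\'el\`ene and Skorobogatov proved this when the transcendental Brauer group is finite and $S$ contains the primes dividing its order \cite[Theorem~3.1]{CTS13}. Bright and Newton showed that the answer is negative in general \cite[Theorem~C]{BN23}, Pagano gave a K3 example over $\bQ$ \cite{Pag22}, and Ambrosi, Newton and Pagano went beyond ordinary reduction \cite{ANP25}. These counterexamples start from a nonzero global $2$-form on $X$. Rationally connected varieties have no such form, and to our knowledge the question has remained open for them.

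By a \emph{residue disc}, we mean a set consisting of all local points with a given reduction on a smooth projective model.

\begin{thm}
\label{thm:Brauer}
For every prime $p$, there exist a number field $K$, a place $v$ above $p$, a smooth projective rationally connected variety $X$ over $K$ of dimension $p+1$, and a class $\alpha\in\Br(X)[p]$ such that
\begin{itemize}
\item $X$ has a $K$-point and has good reduction at $v$, and
\item for every finite extension $L/K_v$, the class $\alpha$ takes all $p$ values in $\Br(L)[p]$ on some residue disc of $X(L)$.
\end{itemize}
Consequently, \eqref{eqn:SD} fails for every $S$ not containing $v$.
\end{thm}

For $p=2$, the example is defined over $\bQ$ and has a short equation. Its Brauer class vanishes at every place except for one prime of good reduction.

\begin{thm}
\label{thm:threefold}
Consider the threefold in $\bP(1,1,1,1,1,2)$ over $\bQ$ defined by
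\begin{equation}
\label{eqn:threefold}
\ell_1+\ell_2+\ell_3+\ell_4+\ell_5=0,
\qquad
w^2=\sum_{i=1}^5\prod_{j\neq i}\ell_j,
\end{equation}
and let $X$ be its blow-up at the ten points where three of the $\ell_i$ vanish. Then $X$ is smooth, is unirational over $\bQ$, and has good reduction at $2$. There is a class $\alpha\in\Br(X)[2]$ that
\begin{itemize}
\item vanishes on $X(\bQ_v)$ for every place $v\neq2$, and
\item takes both values on some residue disc of $X(L)$, for every finite extension $L/\bQ_2$.
\end{itemize}
In particular, $X(\bQ)$ is not dense in $X(\bQ_2)$.
\end{thm}

\begin{rmk}
\label{rmk:history}
The threefold \eqref{eqn:threefold} is a double solid branched along a quartic symmetroid. Such varieties and their Brauer classes are due to Artin and Mumford \cite{AM72}, and we use their classical description by webs of quadrics \cite{Bea16}. Its reduction is birational to an inseparable double cover of $\bP^3$, the kind of variety used by Koll\'ar in \cite{Kol95}. What we observe is that the blow-up of the nodes remains smooth in this reduction. For odd $p$, we follow the strategy of killing the ramification of a Brauer class by a fibration, which goes back to \cite{AM72,CTO89} and was carried out with Fano hypersurface fibers by Schreieder \cite{Sch21}. Our task is to do this on a model that is smooth in residue characteristic $p$. One ingredient is the $\mu_p$-version of the Godeaux--Serre construction \cite{Ser58}.

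Koll\'ar and Szab\'o expect their results to hold for Fano varieties with no separability assumption. We do not settle that case.
\end{rmk}

\subsubsection*{Organization of the paper}
Section~\ref{sect:evaluation} recalls how Brauer classes are evaluated and contains a lemma on local symbols. In Section~\ref{sect:threefold}, we treat the prime $2$ and prove Theorem~\ref{thm:threefold}. The prime $p$ is odd in Sections~\ref{sect:model} and~\ref{sect:class}, where we first build the smooth model and then produce and evaluate the Brauer class. Theorems~\ref{thm:zeroCycles} and~\ref{thm:Brauer} are deduced in Section~\ref{sect:consequences}, together with some further consequences.

\section{Evaluating Brauer classes}
\label{sect:evaluation}

Let $X$ be a smooth variety over a field of characteristic zero. We use three standard facts, for which we refer to \cite{CTS21}.
\begin{itemize}
\item \emph{Purity.} The group $\Br(X)$ consists of the Brauer classes of the function field that have trivial residue along every prime divisor of $X$.
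\item \emph{Continuity.} Over a local field $L$, each $\alpha\in\Br(X)$ defines a locally constant map $X(L)\to\Br(L)$.
\item \emph{Rational equivalence.} If $X$ is projective, this map extends to a homomorphism $\CH_0(X)\to\Br(L)$.
\end{itemize}

Over a field with a fixed primitive $p$-th root of unity, we write $(a,b)$ for the class of the symbol algebra of degree $p$. If $\nu$ is a discrete valuation of residue characteristic different from $p$ and $\nu(a)=0$, then the residue of $(a,b)$ is the class of $\overline{a}^{\,\nu(b)}$ modulo $p$-th powers. This fixes our sign convention. For a $p$-adic field $L$, we denote by $\cO_L$, $\fm$ and $\pi$ the ring of integers, its maximal ideal and a uniformizer.

\begin{lemma}
\label{lem:symbol}
Let $L$ be a $p$-adic field containing the $p$-th roots of unity, let $\omega\in L$ be a root of unity of order prime to $p$, and put $a=\omega(1+\pi)$. Then $b\mapsto(a,b)$ maps $1+\fm$ onto $\Br(L)[p]$.
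\end{lemma}

\begin{proof}
The element $\omega$ is a $p$-th power, and $(1+\xi)^p-(1+\pi)$ is an Eisenstein polynomial in $\xi$. So $L(a^{1/p})/L$ is cyclic and totally ramified of degree $p$. By local class field theory, some unit $b$ is not a norm from this extension, which means that $(a,b)\neq0$ \cite[Chapters~V and~XIV]{Ser79}. Roots of unity of order prime to $p$ are norms, so we can take $b\in1+\fm$. The map is a homomorphism to a group of order $p$, hence it is onto.
\end{proof}

\section{A double solid with good reduction at two}
\label{sect:threefold}

We prove Theorem~\ref{thm:threefold} in this section. The right hand side of the second equation in \eqref{eqn:threefold} is the determinant of a symmetric matrix. Both the smoothness of the model and the values of the Brauer class will be read off from this matrix.

\subsection{A web of symmetric matrices}

Let $W\subset\bZ^5$ be the lattice of vectors $\ell$ with $\sum\ell_i=0$, and let $V$ be a second copy of it with coordinates $z_1,\dots,z_5$. To each $\ell$, we attach the symmetric bilinear form $\sum\ell_iz_iz_i'$ on $V$ and the quadratic form $q_\ell=\sum\ell_iz_i^2$. In the coordinates $z_1,\dots,z_4$, the bilinear form has matrix
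$$
M(\ell)=\diag(\ell_1,\ell_2,\ell_3,\ell_4)+\ell_5\,\mathbf{1},
\qquad\text{so that}\qquad
\det M(\ell)=\sum_{i=1}^5\prod_{j\neq i}\ell_j,
$$
where $\mathbf{1}$ is the matrix with all entries equal to $1$.

\begin{lemma}
\label{lem:web}
Let $F$ be a field and let $\ell\in W\otimes F$ be nonzero.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item\label{web:rank} The rank of $M(\ell)$ is at least $2$. It equals $2$ if and only if $\ell$ is proportional to a permutation of $(1,-1,0,0,0)$.
\item\label{web:diag} If $F$ has characteristic $2$, then taking the diagonal entries of $M$ defines an isomorphism $W\otimes F\cong F^4$.
\end{enumerate}
\end{lemma}

\begin{proof}
A vector $z\in V\otimes F$ is in the radical if and only if $\ell_1z_1=\dots=\ell_5z_5$. If no $\ell_i$ vanishes, the radical has dimension at most $1$. If exactly $r\geq1$ of them vanish, the radical consists of the vectors supported on those $r$ coordinates, so it has dimension $r-1$. The relation $\sum\ell_i=0$ forces $r\leq3$, and \ref{web:rank} follows.

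The diagonal entries are $\ell_i+\ell_5$ for $i\leq4$. If they vanish in characteristic $2$, then all five $\ell_i$ are equal, and $\sum\ell_i=0$ shows that they are zero. This proves \ref{web:diag}.
\end{proof}

\subsection{The smooth model}

Let $\cY$ be the double cover of $\bP^3$ defined by \eqref{eqn:threefold} over the local ring $\bZ_{(2)}$. The ten permutations of $(1:-1:0:0:0)$, with $w=0$, are disjoint sections of $\cY$. Let $\cX$ be the blow-up of $\cY$ along them. Its generic fiber is $X$.

\begin{prop}
\label{prop:smooth2}
The scheme $\cX$ is smooth and projective over $\bZ_{(2)}$.
\end{prop}

\begin{proof}
Since $\cX$ is projective, it suffices to check smoothness at the points of the special fiber.

First consider a point of $\cY$ in characteristic $2$ at which the equation $w^2=\det M$ has zero differential. For symmetric matrices in characteristic $2$, the off-diagonal terms of Jacobi's formula cancel in pairs, so
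$$
d(\det M)=\sum_{i=1}^4\adj(M)_{ii}\,dM_{ii}.
$$
By Lemma~\ref{lem:web}~\ref{web:diag}, the forms $dM_{ii}$ are independent. Hence $\adj(M)$ has zero diagonal. If $M$ has rank $4$, then $M^{-1}$ is alternating, hence so is $M$, and the same lemma gives $\ell=0$. If $M$ has rank $3$, then $\adj(M)$ is symmetric of rank one, and such a matrix has a nonzero diagonal entry. So $M$ has rank $2$, and the point lies on one of the ten sections.

It remains to examine the exceptional divisors. By symmetry, we may work at $(1:-1:0:0:0)$ in the chart $\ell_1=1$. Let $s_1,s_2,s_3$ be the elementary symmetric polynomials in $\ell_3,\ell_4,\ell_5$. Then $\ell_2=-1-s_1$, and the equation of $\cY$ in $\bA^4$ becomes
$$
(w^2+s_2)+s_1s_2+s_1s_3=0.
$$
The exceptional divisor is the quadric $w^2+s_2=0$ in $\bP^3$. In characteristic $2$, its only singular point is $(w:\ell_3:\ell_4:\ell_5)=(1:1:1:1)$, so this is the only point left to check. Use the chart of the blow-up in which $t=\ell_5$ defines the exceptional divisor, and mark the variables divided by $t$ with a prime. The equation of $\cX$ is
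$$
(w'^2+s_2')+t\,s_1's_2'+t^2s_1's_3'=0.
$$
At our point, its derivative with respect to $t$ is $s_1's_2'=9$, which is nonzero in $\bF_2$.
\end{proof}

\begin{lemma}
\label{lem:unirational}
The threefold $X$ is geometrically irreducible and unirational over $\bQ$.
\end{lemma}

\begin{proof}
The first claim holds because $X$ is smooth and geometrically connected. Let $G^\circ$ be the open subset of the Grassmannian of planes $\Pi\subset V\otimes\bQ$ on which $\ell\mapsto q_\ell|_\Pi$ maps onto the space of quadratic forms on $\Pi$. Taking the kernel defines a morphism $\phi\colon G^\circ\to\bP^3$. On the plane
$$
z=(5a,\;5b,\;3a+4b,\;4a-3b,\;-12a-6b),
$$
the forms $z_1^2-z_2^2$, $z_3^2-z_1^2$ and $z_5^2-z_1^2$ are independent, while $z_1^2+z_2^2-z_3^2-z_4^2$ vanishes. So this plane lies in $G^\circ$ and maps to $(1:1:-1:-1:0)$, where $\det M=1$. The lines on a smooth quadric surface form a curve, so this fiber of $\phi$ has dimension at most $1$. As $\dim G^\circ=4$, the map $\phi$ is dominant. Over the function field of $G^\circ$, the form $q_\ell$ is hyperbolic, so its determinant is a square. Therefore $\phi$ lifts to a dominant rational map to $X$.
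\end{proof}

\subsection{The Clifford class}

Let $q\cong\langle d_1,d_2,d_3,d_4\rangle$ be a nondegenerate quadratic form with square determinant over a field of characteristic different from $2$. Its Clifford invariant is the quaternion class
$$
c(q)=(-d_1d_2,\,-d_1d_3).
$$
It does not depend on the diagonalization, and it does not change when $q$ is scaled \cite[Chapter~V]{Lam05}. We define $\alpha=c(q_\ell)\in\Br(\bQ(X))[2]$.

\begin{lemma}
\label{lem:residue2}
Let $A$ be a discrete valuation ring in which $2$ is invertible, and let $F$ be its fraction field. Suppose that $\ell\in W\otimes F$ and that $\det M(\ell)$ is a nonzero square. Then $c(q_\ell)$ has trivial residue.
\end{lemma}

\begin{proof}
Scale $\ell$ so that it is integral with nonzero reduction, and diagonalize $q_\ell$ over $A$. By Lemma~\ref{lem:web}~\ref{web:rank}, we may assume that $d_1$ and $d_2$ are units. If a third $d_i$ is a unit, then $c(q_\ell)$ is a symbol of units. Otherwise the reduction of $q_\ell$ has rank $2$, so it is a multiple of some $z_i^2-z_j^2$. In that case $-d_1d_2$ is a square in the residue field.
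\end{proof}

By purity, $\alpha\in\Br(X)$. Near a point with $\det M\neq0$, the form can be diagonalized over the local ring, so the value of $\alpha$ at that point is $c(q_\ell)$.

\begin{prop}
\label{prop:eval2}
For every finite extension $L/\bQ_2$, the class $\alpha$ takes both values on the residue disc of $X(L)$ above the point $\ell=(1,1,1,1,0)$, $w=1$.
\end{prop}

\begin{proof}
Consider the morphism $(A,\ell)\mapsto A^{\mathsf T}M(\ell)A$ from $\GL_4\times W$ to the space of symmetric matrices. In characteristic $2$, we have $M(1,1,1,1,0)=I$, and the differential at $A=I$, $\ell=(1,1,1,1,0)$ is
$$
(\dot A,\dot\ell)\longmapsto\dot A+\dot A^{\mathsf T}+M(\dot\ell).
$$
The matrices $\dot A+\dot A^{\mathsf T}$ are all the symmetric matrices with zero diagonal. So the differential is surjective by Lemma~\ref{lem:web}~\ref{web:diag}.

Let $a,b\in1+\fm$. By Hensel's lemma, there exist $A\equiv I$ and $\ell\equiv(1,1,1,1,0)$ modulo $\fm$ such that
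$$
A^{\mathsf T}M(\ell)A=\diag(1,-a,-b,ab).
$$
Putting $w=ab/\det A$ gives a point in our residue disc, at which the value of $\alpha$ is $(a,b)$. Now apply Lemma~\ref{lem:symbol}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threefold}]
In view of Propositions~\ref{prop:smooth2} and~\ref{prop:eval2} and Lemma~\ref{lem:unirational}, what is left is to evaluate $\alpha$ at the places $v\neq2$. By continuity, we may restrict to points with $\det M\neq0$. If $v$ is an odd prime, the value has trivial residue by Lemma~\ref{lem:residue2}, so it is zero. Over $\bR$, the values of $q_\ell$ on the ten vectors $e_i-e_j$ with $i<j$ add up to $4\sum\ell_i=0$. Hence $q_\ell$ is indefinite. Its determinant is positive, so it is hyperbolic and $c(q_\ell)=0$.

By global reciprocity, $\alpha$ also vanishes on the image of $X(\bQ)$ in $X(\bQ_2)$. This image therefore misses the nonempty open set on which $\alpha\neq0$.
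\end{proof}

\begin{eg}
Suppose that $\ell_1\equiv\dots\equiv\ell_4\equiv1\pmod4$. Then $M(\ell)\equiv I\pmod 4$, so $q_\ell$ can be diagonalized over $\bZ_2$ with all $d_i\equiv1\pmod4$. The value of $\alpha$ is then $(-1,-1)\neq0$. Hence \eqref{eqn:threefold} has no integer solution satisfying these congruences. It has the $2$-adic solution $\ell=(1,1,1,1,-4)$, $w=\sqrt{-15}$.
\end{eg}

\section{Smooth models at odd primes}
\label{sect:model}

Fix an odd prime $p$. We construct a smooth projective scheme whose generic fiber is fibered in Fano hypersurfaces over a rational surface.

Let $K$ be a number field containing the $p$-th roots of unity, $v$ a place above $p$, $R\subset K$ its valuation ring, and $k$ the residue field. We will replace $K$ finitely many times by a finite extension, and $v$ by a place above it. In particular, a general choice made over $\overline{k}$ can be assumed to be defined over $k$, and can then be lifted to $R$.

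\subsection{The base surface}
\label{subsect:base}

Choose an elliptic curve $D$ over $R$ with ordinary reduction and origin $o$. After enlarging $K$, there is a point $o'\in D(R)$ of order $p$ with nonzero reduction. The pencils $|o+o'|$ and $|2o|$ have no common divisor on any fiber. They therefore embed $D$ into $Q=\bP^1_R\times\bP^1_R$ as a divisor of bidegree $(2,2)$. Put
$$
H=\cO(1,1),\qquad\Lambda=\cO(1,-1).
$$
Then $\Lambda|_D$ has order $p$ on each fiber. Fix a nowhere vanishing section $\gamma$ of $\Lambda^p|_D$.

Choose a form $C$ of bidegree $(p+2,p+2)$ whose zero locus meets $D_k$ transversally. The scheme $\Sigma=D\cap\{C=0\}$ is finite \'etale over $R$. Let $B\to Q$ be the blow-up of $\Sigma$, with exceptional divisor $E$. This is a smooth projective family of rational surfaces. We keep the names $D$, $H$ and $\Lambda$ for the strict transform and the pullbacks, and we set
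$$
N=H^{p+2}(-E)\cong\cO_B(D)\otimes H^p.
$$
We need three sections on $B$:
\begin{itemize}
\item the section $s$ of $\cO_B(D)$ that defines $D$,
\item the section $t$ of $N$ induced by $C$, which vanishes nowhere on $D$, and
\item a section $G$ of $N\otimes\Lambda^p$ such that $G|_D=\gamma\,t|_D$.
\end{itemize}
To obtain $G$, note that $H^1(Q,\cO(2p,0))=0$, so $\gamma\,C|_D$ extends to a form of bidegree $(2p+2,2)$ on $Q$. This form vanishes on $\Sigma$, and we divide it by the equation of $E$.

The twist by $H^{p+2}$ of the ideal of $\Sigma$ is globally generated. It follows that
\begin{equation}
\label{eqn:veryAmple}
N\otimes\cO(a,b)\text{ is very ample on }B\text{ for all }a,b\geq1.
\end{equation}

Let $U\subset B$ be an affine open subset on which $t$ does not vanish and on which $H$ and $\Lambda$ have generators $h$ and $\lambda$. Consider the functions
$$
x=\frac{s\,h^p}{t},\qquad g=\frac{G}{t\,\lambda^p}.
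$$
Then $x$ defines $D\cap U$, and $g|_D=\gamma/\lambda^p$. We say that $U$ is a \emph{chart} if $g$ is a unit and $(x,g)\colon U\to\bA^2_R$ is \'etale.

\begin{lemma}
\label{lem:charts}
The charts cover $D$.
\end{lemma}

\begin{proof}
A change of $\lambda$ multiplies $g$ by the $p$-th power of a unit. So the forms $dg/g$ glue to a global $1$-form on $D_k$. If this form were zero, then $\gamma$ would locally be a $p$-th power on $D_k$. Its $p$-th roots, being unique, would glue and trivialize $\Lambda|_{D_k}$, which is impossible. A nonzero $1$-form on an elliptic curve vanishes nowhere. Hence $(x,g)$ is \'etale at every point of $D_k$. An open set containing $D_k$ contains $D$ by properness.
\end{proof}

\subsection{A modified projective bundle}
\label{subsect:ambient}

Consider the vector bundle
$$
\cV=\cO_B\oplus H^{-1}\oplus\dots\oplus H^{-(p-1)}\oplus\Lambda.
$$
We label its summands by variables $z_0,\dots,z_{p-1},y$. Over a chart, these variables stand for the generators $h^{-i}$ and $\lambda$. For $\mu=(\mu_0,\dots,\mu_{p-1})$, put $\wt(\mu)=\sum i\mu_i$. Define a graded subalgebra $\cA\subset\Sym\,\cV$ by requiring the coefficient of $z^\mu y^d$ to vanish along $D$ to order at least $\wt(\mu)/p$, and let
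$$
P=\Proj_B\cA.
$$
Over $B\setminus D$, this is the $\bP^p$-bundle $\bP(\cV)$. Over a chart $U$, we adjoin a root $e$ of $e^p=x$ and put $u_i=e^iz_i$. Comparing monomial bases gives
\begin{equation}
\label{eqn:invariants}
\cA(U)=\Big(\frac{\cO(U)[e]}{(e^p-x)}\,[u_0,\dots,u_{p-1},y]\Big)^{\mu_p},
\end{equation}
where $\mu_p$ acts with weight $1$ on $e$, weight $i$ on $u_i$, and weight $0$ on $y$. In particular, $P$ is projective over $B$. We will use two kinds of affine open subsets of $P$ over $U$.

\medskip\noindent\textbf{The open set $P_y$ where $y\neq0$.}
Set $y=1$ and define
$$
T=\Spec R[e,u_1,\dots,u_{p-1}]^{\mu_p}.
$$
By \eqref{eqn:invariants}, the projection
$$
\rho\colon P_y\longrightarrow T\times\bA^1_{u_0}
$$
is a base change of $x\colon U\to\bA^1_R$. So it is smooth of relative dimension $1$, and $dg$ generates its relative differentials.

\medskip\noindent\textbf{The open set $P_{ij}$ where $u_iu_j\neq0$, for $i\neq j$.}
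Here $\tau=u_i/u_j$ is a unit of nonzero weight. Multiply each of $e$, $y/u_j$ and $u_l/u_j$ (for $l\neq i,j$) by the power $\tau^n$ with $0\leq n\leq p-1$ that makes it invariant. Call the results $e'$, $y'$ and $u_l'$, and put $\theta=\tau^p$. The coordinate ring of $P_{ij}$ is then
\begin{equation}
\label{eqn:Pij}
\cO(U)[\theta^{\pm1},e',y',u_l']\,/\,(e'^p-x\theta^{n})
\end{equation}
for some $n$. It is \'etale over $R[g,\theta^{\pm1},e',y',u_l']$, hence smooth over $R$. The closed subscheme $e'=y'=0$ is $(D\cap U)\times S_{ij}$, where $S_{ij}=\Spec R[\theta^{\pm1},u_l']$.

\medskip
The \emph{vertex} of $T$ is the locus where all nonconstant monomials vanish.

\begin{lemma}
\label{lem:toric}
There is a monomial ideal $J$ on $T$, whose zero set is the vertex, such that $\Bl_JT$ is smooth over $R$.
\end{lemma}

\begin{proof}
The scheme $T$ is the toric variety over $R$ associated with the positive orthant and the lattice $\bZ^p+\bZ\cdot\frac1p(1,1,2,\dots,p-1)$. No coordinate of the extra generator is an integer, so all proper faces of the orthant are regular. By toric resolution \cite[Theorem~11.1.9]{CLS11}, a sequence of star subdivisions produces a regular fan without subdividing these faces. The new rays are interior, so the exceptional divisors lie over the vertex. At each step, the negative of the new divisor is relatively ample. Hence there is an effective exceptional divisor whose negative is very ample over $T$, and we take for $J$ the ideal generated by the monomials that are sections of this negative. The construction only involves the fan, so it is valid over $R$.
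\end{proof}

\subsection{The hypersurface and its resolution}
\label{subsect:hypersurface}

\begin{lemma}
\label{lem:Phi}
After enlarging $K$, there is a $\mu_p$-invariant form $\Phi(u)=\sum c_\mu u^\mu$ of degree $p$ over $R$ such that
\begin{enumerate}[label=\textup{(\arabic*)}]
\item\label{Phi:powers} each $u_i^p$ has a unit coefficient, and the coefficient of $u_0^p$ is $1$,
\item\label{Phi:smooth} for all $i\neq j$, the function $\Phi/u_j^p$ on the special fiber of $S_{ij}$ has nonzero differential at each of its zeros, and
\item\label{Phi:d} the reduction of $\Phi$ has a nonzero partial derivative.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $1$, $\theta$ and $u_l'$ are the quotients by $u_j^p$ of the invariant monomials $u_j^p$, $u_i^p$ and $u_lu_i^nu_j^{p-1-n}$ of degree $p$. They embed $S_{ij}$, so \ref{Phi:smooth} holds for a general $\Phi$ by Bertini's theorem. Since $p\geq3$, the invariant monomial $u_0^{p-2}u_1u_{p-1}$ shows that \ref{Phi:d} holds for a general $\Phi$. The same is true of \ref{Phi:powers} after scaling.
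\end{proof}

For an invariant monomial $u^\mu$ of degree $p$, the integer $n(\mu)=\wt(\mu)/p$ lies between $0$ and $p-1$. Given a section $f'$ of $\Sym^p\cV\otimes N^{p+1}(-pD)$, define
$$
f=\sum_\mu c_\mu\,s^{n(\mu)}t^{p+1-n(\mu)}z^\mu\;-\;t^pG\,y^p\;+\;s^pf'.
$$
This is a section of $\cA_p\otimes N^{p+1}$. Let $\cY\subset P$ be its zero scheme. Over a chart, we trivialize $N$ by $t$, and the equation takes the form
\begin{equation}
\label{eqn:local}
f=\Phi(u)-g\,y^p+x\,r\qquad\text{with }r\in\cA_p(U).
\end{equation}

\begin{lemma}
\label{lem:offD}
After enlarging $K$, we can choose $f'$ so that $\cY$ is smooth over $R$ at all points of its special fiber that do not lie over $D$.
\end{lemma}

\begin{proof}
We have $N^{p+1}(-pD)=N\otimes H^{p^2}$. So the coefficient of $z^\mu y^d$ in $f'$ is a section of $N\otimes H^{p^2-\wt(\mu)}\otimes\Lambda^d$, where $\sum\mu_i=p-d$. Since
$$
p^2-\wt(\mu)-d\;\geq\;p^2-(p-1)(p-d)-d\;=\;p+(p-2)d\;>\;0,
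$$
all these line bundles are very ample by \eqref{eqn:veryAmple}. Hence the sections $f'$ embed $\bP(\cV)$. At a point of the special fiber where $s\neq0$, the first-order jet of $f$ can therefore be prescribed arbitrarily by varying $f'$. By the dimension count in Bertini's theorem, for a general $f'$ this jet vanishes at no such point.
\end{proof}

We fix such an $f'$. Let $Z\subset\cY$ be the closed subset lying over $D$ on which $u_1^p,\dots,u_{p-1}^p$ vanish. By \eqref{eqn:local} and Lemma~\ref{lem:Phi}~\ref{Phi:powers},
\begin{equation}
\label{eqn:Z}
y\neq0\quad\text{and}\quad g=(u_0/y)^p\qquad\text{at every point of }Z.
\end{equation}
In $\cY\cap P_y$, the set $Z$ is the preimage of the vertex of $T$, so it is the zero set of the pullback of $J$. A change of $h$ and $\lambda$ multiplies each monomial by a unit. These pullbacks therefore glue, together with the unit ideal on $\cY\setminus Z$, to an ideal sheaf $\cJ$ on $\cY$. We define
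$$
\cX=\Bl_\cJ\cY,\qquad X=\cX_K.
$$

\begin{prop}
\label{prop:smoothOdd}
The scheme $\cX$ is smooth and projective over $R$, and $X$ is a rationally connected variety of dimension $p+1$.
\end{prop}

\begin{proof}
Projectivity is clear, so it suffices to check smoothness along the special fiber. Let $\xi$ be a point in the special fiber of $\cY$. By Lemma~\ref{lem:offD}, we may assume that $\xi$ lies over $D$, and we work over a chart.

Suppose that $y\neq0$ at $\xi$. By \eqref{eqn:local}, the differential of $f$ relative to $\rho$ is $-dg+x\,dr$, which is nonzero at $\xi$. So $\cY\to T\times\bA^1$ is \'etale near $\xi$. Blowing up commutes with flat base change, so $\cX$ is \'etale over $\Bl_JT\times\bA^1$ above a neighborhood of $\xi$. It is smooth there by Lemma~\ref{lem:toric}.

Suppose that $y=0$ at $\xi$. Then $\Phi(u)=0$, so by Lemma~\ref{lem:Phi}~\ref{Phi:powers} two of the coordinates $u_i$, $u_j$ are nonzero. Thus $\xi$ lies in the subscheme $(D\cap U)\times S_{ij}$ of the smooth scheme $P_{ij}$. On this subscheme, $f/u_j^p$ restricts to $\Phi/u_j^p$, whose differential at $\xi$ is nonzero by Lemma~\ref{lem:Phi}~\ref{Phi:smooth}. Hence $\cY$ is smooth at $\xi$, and $\cX=\cY$ near $\xi$.

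These descriptions show that $X$ has pure dimension $p+1$. The fibers of $\cY\to B$ over $D$ have dimension $p-1$, so no component of $X$ maps into $D$. Over $B_K\setminus D_K$, the fibers are geometrically connected, since each is cut out by one equation in $\bP^p$. So $X$ is geometrically irreducible. The generic fiber of $X\to B_K$ is a hypersurface of degree $p$ in $\bP^p$, and it is smooth because $K$ has characteristic zero. It is therefore Fano, hence rationally connected \cite{Cam92,KMM92}. As $B_K$ is geometrically rational, $X$ is rationally connected by \cite[Corollary~1.3]{GHS03}.
\end{proof}

\section{The Brauer class at odd primes}
\label{sect:class}

We keep the notation of Section~\ref{sect:model}. The class $\alpha$ is pulled back from $B_K\setminus D_K$. We show that it extends to $X$, and then evaluate it at points that lie over a small $p$-adic neighborhood of $D$.

\subsection{Removing the ramification}

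The $\mu_p$-torsors obtained by extracting a $p$-th root of $g$ on the charts glue to a class $\chi\in H^1(D_K,\mu_p)=H^1(D_K,\bZ/p\bZ)$. In the Gysin sequence over $\overline{K}$,
$$
H^2\big((B\setminus D)_{\overline{K}},\mu_p\big)\longrightarrow H^1(D_{\overline{K}},\bZ/p\bZ)\longrightarrow H^3(B_{\overline{K}},\mu_p),
$$
the last group is zero because $B_{\overline{K}}$ is a rational surface. After enlarging $K$, we thus obtain a class $\alpha_0\in\Br(B_K\setminus D_K)[p]$ with residue $\chi$ along $D_K$. For each chart $U$, purity gives
\begin{equation}
\label{eqn:alphaLocal}
\alpha_0=(g,x)+\beta\qquad\text{for some }\beta\in\Br(U_K).
\end{equation}
Let $\alpha$ be the pullback of $\alpha_0$ to the function field of $X$.

\begin{prop}
\label{prop:unramified}
The class $\alpha$ belongs to $\Br(X)$.
\end{prop}

\begin{proof}
Let $\Gamma\subset X$ be a prime divisor with valuation $\nu$, and let $\xi\in\cY$ be the image of its generic point. If $\xi$ does not lie over $D$, then $\alpha$ is unramified along $\Gamma$. Otherwise, \eqref{eqn:alphaLocal} shows that its residue is the class of $\overline{g}^{\,\nu(x)}$. There are three cases.
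\begin{itemize}
\item If $\xi\in Z$, then $\overline{g}$ is a $p$-th power by \eqref{eqn:Z}.
\item If $\xi\notin Z$ and $y\neq0$ at $\xi$, then $u_i\neq0$ for some $i\geq1$. Choose $n\geq0$ such that $e(u_i/y)^n$ is invariant. The $p$-th power of this function is $x$ times a unit at $\xi$, so $p$ divides $\nu(x)$.
\item If $y=0$ at $\xi$, then $\xi\in P_{ij}$ for some $i\neq j$, and $p$ divides $\nu(x)$ by \eqref{eqn:Pij}.
\end{itemize}
The residue is trivial in each case, and we conclude by purity.
\end{proof}

\subsection{Values on a residue disc}

Choose a chart $U$ and a point $\overline{b}\in(D\cap U)(k)$. By Lemma~\ref{lem:Phi}~\ref{Phi:d}, there is a vector in $\overline{k}{}^{\,p}$ with nonzero coordinates at which neither $\Phi$ nor $d\Phi$ vanishes. After scaling it and enlarging $K$, we obtain $\overline{u}\in(k^*)^p$ with
\begin{equation}
\label{eqn:ubar}
\Phi(\overline{u})=g(\overline{b}),\qquad d\Phi(\overline{u})\neq0.
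\end{equation}
The values $e=0$, $u=\overline{u}$, $y=1$ define a $k$-point $\overline{\xi}$ of $\cY\setminus Z$ over $\overline{b}$. We regard it as a point of $\cX$.

\begin{prop}
\label{prop:evalOdd}
For every finite extension $L/K_v$, the class $\alpha$ takes all $p$ values on the residue disc of $X(L)$ above $\overline{\xi}$.
\end{prop}

\begin{proof}
Let $\omega\in\cO_L$ be the Teichm\"uller lift of $g(\overline{b})$, and put $a=\omega(1+\pi)$. Since $(x,g)$ is \'etale, it maps the set of points of $U(\cO_L)$ reducing to $\overline{b}$ homeomorphically onto $\fm\times(\omega+\fm)$. For $c\in1+\fm$ and $m\geq1$, let $b_{c,m}$ be the point with
$$
x=c\,\pi^{pm},\qquad g=a.
$$

We first lift $b_{c,m}$ to $X$. Set $y=1$ and $z_i=\pi^{-im}\zeta_i$, where the $\zeta_i$ are new variables. The algebra $\cA(U)$ is spanned over $\cO(U)$ by the monomials $x^nz^\mu y^d$ with $pn\geq\wt(\mu)$. Such a monomial becomes
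$$
c^{\,n}\,\pi^{m(pn-\wt(\mu))}\,\zeta^\mu.
$$
This is integral. Its reduction is $\zeta^\mu$ if $pn=\wt(\mu)$, and zero otherwise. By \eqref{eqn:local}, the equation $f$ thus becomes a polynomial in $\cO_L[\zeta]$ whose reduction is $\Phi(\zeta)-g(\overline{b})$. By \eqref{eqn:ubar} and Hensel's lemma, it has a zero with $\zeta\equiv\overline{u}$. This zero is an $\cO_L$-point of $\cY\cap P_y$, and the same computation shows that it reduces to $\overline{\xi}$. We obtain a point $\xi_{c,m}$ over $b_{c,m}$ in the required residue disc.

The point $b_{c,m}$ does not lie on $D_L$, so \eqref{eqn:alphaLocal} gives
$$
\alpha(\xi_{c,m})=(a,c\,\pi^{pm})+\beta(b_{c,m})=(a,c)+\beta(b_{c,m}).
$$
As $m\to\infty$, the points $b_{c,m}$ converge, uniformly in $c$, to the point $b_\infty\in U(L)$ with $x=0$ and $g=a$. For large $m$, continuity gives $\beta(b_{c,m})=\beta(b_\infty)$ for all $c$. By Lemma~\ref{lem:symbol}, the term $(a,c)$ takes $p$ different values as $c$ varies.
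\end{proof}

\section{Consequences for zero-cycles and rational points}
\label{sect:consequences}

We now deduce the first two theorems of the introduction. We then show that $A_0$ can be arbitrarily large, and compare the examples with the known positive results.

\subsection{The Brauer--Manin set}

\begin{proof}[Proof of Theorem~\ref{thm:Brauer}]
For $p=2$, we take $K=\bQ$ and the threefold of Theorem~\ref{thm:threefold}. It is unirational over $\bQ$, so it is rationally connected and has rational points. For odd $p$, we use Propositions~\ref{prop:smoothOdd}, \ref{prop:unramified} and~\ref{prop:evalOdd}. Their conclusions persist when $K$ is enlarged, so we may assume that $X(K)\neq\emptyset$.

A $K$-point gives an element of the Brauer--Manin set. Replace its component at $v$ by a point of $X(K_v)$ at which $\alpha$ takes another value. The resulting adelic point is not orthogonal to $\alpha$. This contradicts \eqref{eqn:SD} whenever $v\notin S$.
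\end{proof}

The variety $X$ is rationally connected, so its geometric Picard group is finitely generated and torsion-free. Its smooth model at $v$ spreads out over the $S$-integers for some finite set $S$ not containing $v$. So all the hypotheses of Swinnerton-Dyer's question are satisfied.

\subsection{Chow groups and R-equivalence}

\begin{proof}[Proof of Theorem~\ref{thm:zeroCycles}]
Take $X$ and $\alpha$ from Theorem~\ref{thm:Brauer}, and let $L_0=K_v$. For a finite extension $L/L_0$, choose $p$ points in one residue disc at which $\alpha$ takes distinct values. Evaluation of $\alpha$ is a homomorphism
$$
A_0(X_L)\longrightarrow\Br(L)[p]\cong\bZ/p\bZ,
$$
and it is nonzero on the difference of any two of these points. So it is surjective, and no two of the points are rationally equivalent. Since R-equivalent points are rationally equivalent, no two of them are R-equivalent either.
\end{proof}

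\begin{cor}
For every prime $p$ and every $n\geq1$, there is a rationally connected variety over a $p$-adic field, with good reduction, whose group $A_0$ surjects onto $(\bZ/p\bZ)^n$.
\end{cor}

\begin{proof}
Take the product $X^n$ and the pullbacks of $\alpha$ from its $n$ factors. The difference of two points that agree in all factors but one is detected only by the corresponding pullback.
\end{proof}

\begin{rmk}
Koll\'ar proved that the specialization maps on $\CH_0$ and on R-equivalence classes are bijective when the special fiber is separably rationally connected \cite[Theorem~2]{Kol04}. By Theorem~\ref{thm:zeroCycles}~(2), neither map is injective for our models, however large the residue field is. In particular, their special fibers do not satisfy the hypothesis of that theorem.

Bright and Newton proved that a place of good reduction plays no role in the Brauer--Manin obstruction if its ramification index is less than $p-1$ and the special fiber has no nonzero global $1$-form \cite[Theorem~D]{BN23}. The threefold of Theorem~\ref{thm:threefold} sits at ramification index exactly $p-1$, and by \cite{CT83} its dimension is the smallest possible in Theorem~\ref{thm:zeroCycles}. For odd $p$, we have not tried to minimize the dimension or the ramification.
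\end{rmk}

\begin{thebibliography}{KMM92}

\bibitem[AM72]{AM72}
M.~Artin and D.~Mumford, \emph{Some elementary examples of unirational varieties which are not rational}, Proc. London Math. Soc. (3) \textbf{25} (1972), 75--95.

\bibitem[ANP25]{ANP25}
E.~Ambrosi, R.~Newton, and M.~Pagano, \emph{Wild Brauer classes via prismatic cohomology} (2025). Preprint, arXiv:2509.22025.

\bibitem[Bea16]{Bea16}
A.~Beauville, \emph{The L\"uroth problem}, Rationality problems in algebraic geometry, Lecture Notes in Math., vol.~2172, Springer, 2016, pp.~1--27.

\bibitem[BN23]{BN23}
M.~Bright and R.~Newton, \emph{Evaluating the wild Brauer group}, Invent. Math. \textbf{234} (2023), 819--891.

\bibitem[Cam92]{Cam92}
F.~Campana, \emph{Connexit\'e rationnelle des vari\'et\'es de Fano}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{25} (1992), 539--545.

\bibitem[CLS11]{CLS11}
D.~A. Cox, J.~B. Little, and H.~K. Schenck, \emph{Toric varieties}, Graduate Studies in Mathematics, vol.~124, American Mathematical Society, 2011.

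\bibitem[CT83]{CT83}
J.-L. Colliot-Th\'el\`ene, \emph{Hilbert's Theorem 90 for $K_2$, with application to the Chow groups of rational surfaces}, Invent. Math. \textbf{71} (1983), 1--20.

\bibitem[CTO89]{CTO89}
J.-L. Colliot-Th\'el\`ene and M.~Ojanguren, \emph{Vari\'et\'es unirationnelles non rationnelles: au-del\`a de l'exemple d'Artin et Mumford}, Invent. Math. \textbf{97} (1989), 141--158.

\bibitem[CTS13]{CTS13}
J.-L. Colliot-Th\'el\`ene and A.~N. Skorobogatov, \emph{Good reduction of the Brauer--Manin obstruction}, Trans. Amer. Math. Soc. \textbf{365} (2013), 579--590.

\bibitem[CTS21]{CTS21}
J.-L. Colliot-Th\'el\`ene and A.~N. Skorobogatov, \emph{The Brauer--Grothendieck group}, Ergebnisse der Mathematik und ihrer Grenzgebiete (3), vol.~71, Springer, 2021.

\bibitem[GHS03]{GHS03}
T.~Graber, J.~Harris, and J.~Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003), 57--67.

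\bibitem[KMM92]{KMM92}
J.~Koll\'ar, Y.~Miyaoka, and S.~Mori, \emph{Rational connectedness and boundedness of Fano manifolds}, J. Differential Geom. \textbf{36} (1992), 765--779.

\bibitem[Kol95]{Kol95}
J.~Koll\'ar, \emph{Nonrational hypersurfaces}, J. Amer. Math. Soc. \textbf{8} (1995), 241--249.

\bibitem[Kol04]{Kol04}
J.~Koll\'ar, \emph{Specialization of zero cycles}, Publ. Res. Inst. Math. Sci. \textbf{40} (2004), 689--708.

\bibitem[KS03]{KS03}
J.~Koll\'ar and E.~Szab\'o, \emph{Rationally connected varieties over finite fields}, Duke Math. J. \textbf{120} (2003), 251--267.

\bibitem[Lam05]{Lam05}
T.~Y. Lam, \emph{Introduction to quadratic forms over fields}, Graduate Studies in Mathematics, vol.~67, American Mathematical Society, 2005.

\bibitem[Pag22]{Pag22}
M.~Pagano, \emph{An example of a Brauer--Manin obstruction to weak approximation at a prime with good reduction}, Res. Number Theory \textbf{8} (2022), Paper No.~63.

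\bibitem[Sch21]{Sch21}
S.~Schreieder, \emph{Torsion orders of Fano hypersurfaces}, Algebra Number Theory \textbf{15} (2021), 241--270.

\bibitem[Ser58]{Ser58}
J.-P. Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, Symposium internacional de topolog\'ia algebraica, Mexico City, 1958, pp.~24--53.

\bibitem[Ser79]{Ser79}
J.-P. Serre, \emph{Local fields}, Graduate Texts in Mathematics, vol.~67, Springer, 1979.

\bibitem[SS10]{SS10}
S.~Saito and K.~Sato, \emph{A finiteness theorem for zero-cycles over $p$-adic fields}, Ann. of Math. (2) \textbf{172} (2010), 1593--1639.

\end{thebibliography}

\end{document}
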